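# Curvature bounds and the singular set for U(1) Seiberg-Witten systems in dimension 4

Claude

*Autonomous unpublished manuscript*

ABSTRACT

This paper proves an a priori $L^1$ bound for the curvature of solutions to the U(1) Seiberg-Witten equations with any number of spinors on a closed 4-manifold. It also shows that a divergent sequence of solutions has a subsequence which, once normalized, converges smoothly off a rectifiable set of finite 2-dimensional measure. The curvature that is lost on this set is one half of an integer multiplicity rectifiable current.

## 1. Introduction

The main result is Theorem 1.1 below. It strengthens the compactness theorem of Taubes [T1] for U(1) Seiberg-Witten systems, whose 3-dimensional predecessor is due to Haydys and Walpuski [HW]. Taubes proved convergence in Sobolev topologies off a closed, nowhere dense set. Theorem 1.1 gives the size and structure of this set, makes the convergence smooth, and describes what becomes of the curvature on the set itself. The rank of the spinor bundle is arbitrary.

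### a) The equations

Let $X$ be a closed, connected, oriented Riemannian 4-manifold. A *self-dual Clifford module* consists of Hermitian bundles $\mathbb S^\pm$ of equal rank with unitary connections, and a parallel map $\mathfrak c:T^*X\to\mathrm{Hom}(\mathbb S^+,\mathbb S^-)$. It is required that $\mathfrak c^\dagger(v)\mathfrak c(w)+\mathfrak c^\dagger(w)\mathfrak c(v)=2\langle v,w\rangle$, and that $\mathrm{cl}(v\wedge w)=\mathfrak c^\dagger(v)\mathfrak c(w)-\mathfrak c^\dagger(w)\mathfrak c(v)$ vanish on $\Lambda^-$.

Fix such a module, a Hermitian line bundle $E$, and an imaginary self-dual 2-form $\omega$. The unknowns are a number $R\ge0$, a unitary connection $A$ on $E$, and a section $a$ of $\mathbb S^+\otimes E$. The equations are

$$F_A^+=-\tfrac14R^2\,\mathrm{cl}^\dagger(a\otimes a^\dagger)+\omega,\qquad D_Aa=0,\qquad\int_X|a|^2=1.\tag{1.1}$$

### b) The main theorem

Let $(R_n,A_n,a_n)$ be solutions with $R_n\to\infty$. After passing to a subsequence, Theorem 1.1 of [T1] provides the following *limit data*:

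- A closed, nowhere dense set $Z$, a smooth connection $\hat A$ on $E|_{X-Z}$, and a smooth section $\nu$ over $X-Z$. They obey $D_{\hat A}\nu=0$, $\mathrm{cl}^\dagger(\nu\otimes\nu^\dagger)=0$ and $\mathrm{Im}(\nu^\dagger\nabla_{\hat A}\nu)=0$.
- A continuous extension of $|\nu|$ to $X$. Its zero set is $Z$, and it is the uniform limit of $|a_n|$.
- Automorphisms $g_n$ of $E|_{X-Z}$ such that $g_n(A_n,a_n)$ converges weakly to $(\hat A,\nu)$ in $L^2_1\times L^2_2$ on compact subsets of $X-Z$.

**Theorem 1.1**: *There are numbers $\kappa>1$ and $\alpha\in(0,1)$, depending only on $X$, the Clifford module, $E$ and $\omega$, such that every solution of (1.1) obeys the following two bounds.*

- *$\int_{B(x,r)}|F_A|\le\kappa r^2$ for every ball $B(x,r)\subset X$.*
- *The $C^{0,\alpha}$ norm of $|a|$ and the $L^{2+\alpha}$ norm of $\nabla_Aa$ are at most $\kappa$.*

*For a sequence of solutions with $R_n\to\infty$, the subsequence and the automorphisms in the limit data can be chosen so that the following also hold.*

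- *$g_n(A_n,a_n)$ converges to $(\hat A,\nu)$ in $C^\infty$ on compact subsets of $X-Z$.*
- *$Z$ is countably 2-rectifiable, $\mathcal H^2(Z\cap B(x,r))\le\kappa r^2$ for every ball, and the $r$-neighborhood of $Z$ has volume at most $\kappa r^2$.*
- *$F_{\hat A}$ is integrable on $X$. There is a rectifiable 2-current $\mathcal Z$ carried by $Z$, with integer multiplicities bounded by $\kappa$, such that*
$$\tfrac i{2\pi}F_{A_n}\ \longrightarrow\ \tfrac i{2\pi}F_{\hat A}+\tfrac12\mathcal Z$$
*weakly as measures on $X$.*

The fourth bullet confirms the expectation stated after Theorem 1.1 in [T1]. The first bullet should be compared with (2.11) of [T1], which bounds the $L^2$ norm of $F_A$ by a multiple of $R+1$.

The closest earlier results concern limits that are $\mathbb Z/2$ harmonic spinors, as in the case of two spinors.

- For these, Taubes [T2] proved that $\dim Z\le2$, and Zhang [Z] proved rectifiability and the Minkowski bound. Li, Parise and Zhang [LPZ] proved smoothness of the branching locus near points of frequency $\frac12$. With more spinors, $\nu$ solves a nonlinear Fueter equation and these theorems do not apply.
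- Parker [P] proved $C^\infty$ convergence for two spinors. His Remark 1.6 explains why his method fails for more.
- In dimension 3, Walpuski and Zhang [WZ] obtained Hölder convergence of $|a_n|$, and Haydys [H] gave $Z$ multiplicities by topological means. Doan [D] analyzed the concentration of curvature for solutions pulled back from a Riemann surface.

To my knowledge, the first and last bullets are new on a general $X$ even for two spinors. They are counterparts of the curvature bound and the limit current in Taubes's work [T3] on symplectic manifolds. Divergent sequences do occur: Nguyen and Thakar [NT] give topological conditions that force non-compactness for every metric.

### c) Spinor bundles of rank 4

Theorem 1.1 does not assert that $\mathcal Z$ is a cycle. This is so in rank 4. Let $\mathcal R$ denote the curvature of $\mathbb S^+$.

**Proposition 1.2**: *If $\mathbb S^+$ has complex rank 4, then $F_{\hat A}=-\frac14\mathrm{tr}\,\mathcal R$. The current $\mathcal Z$ is then an integral cycle whose real homology class is Poincaré dual to $2c_1(E)+\frac12c_1(\mathbb S^+)$. If this class is not zero, then $\mathcal H^2(Z)>0$ and $\{F_{A_n}\}$ is unbounded in $L^p$ for every $p>1$.*

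### d) Contents, and an outline of the proof

Section 2 collects identities, and Sections 3–6 establish the four observations below, in order. Section 7 passes to the limit, and Section 8 proves Proposition 1.2. The theorem of [T1] is used only in the last two sections, to supply the limit data.

OBSERVATION 1: *A corrected frequency function is bounded and monotone at all scales where the spinor is large.*

The frequency function originates with Almgren [Al]. No monotonicity is proved in [T1], but the idea of gaining a power of the spinor's size in the error term is taken from Sections 5 and 6 there.

OBSERVATION 2: *Where the frequency is small, all derivatives are bounded independently of $R$.*

OBSERVATION 3: *The curvature on such a ball is bounded linearly by the drop in frequency at three nearby, non-collinear points where the frequency is not small.*

OBSERVATION 4: *These drops have a bounded sum over all locations and scales.*

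The packing estimate behind the last observation follows the method of Naber and Valtorta [NV1], as adapted to frequency functions in [DMSV] and [Z]. Sums of a similar kind are estimated with neck regions in [JN] and [NV2]. Here, neck regions are replaced by a weight on a tree, built in the spirit of Frostman's lemma.

### e) Conventions

The symbol $c_0$ denotes a large constant that depends only on the fixed data and may grow from line to line. Other subscripts, as in $c_L$, indicate further dependence. The inner product $\langle\,,\rangle$ is always the *real* one, and $\Delta=-d^\dagger d$. Components refer to an orthonormal frame, repeated indices are summed, and $|F|^2=\sum_{j<k}F_{jk}^2$. Differential inequalities are meant weakly. Subsequences are not relabeled.

## 2. Basic identities

### a) Algebra

Write $\psi=Ra$, $F_A=iF$, $\omega=i\varpi$ and $\nabla=\nabla_A$. Define forms that are quadratic in $\psi$ by

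$$\mu_{jk}=\tfrac12\langle i\psi,\mathfrak c_j^\dagger\mathfrak c_k\psi\rangle,\qquad J_k=\langle i\psi,\nabla_k\psi\rangle,\qquad Q_{jk}=\langle i\nabla_j\psi,\nabla_k\psi\rangle .$$

The equations become

$$F^+=\mu+\varpi,\qquad \mathfrak c_k\nabla_k\psi=0.\tag{2.1}$$

(Another normalization of $\mathrm{cl}^\dagger$ only multiplies $R$ by a constant.)

By self-duality, the real span of the $\mathfrak c_j^\dagger\mathfrak c_k$ is a parallel bundle $\mathbb H$ of quaternion algebras, closed under adjoints. Where $\psi\ne0$, let $\nabla^\perp\psi$ be the part of $\nabla\psi$ orthogonal to the real 4-plane $\mathbb H\psi$. The Dirac equation says that

$$\nabla_4\psi=-\textstyle\sum_{k\le3}\mathfrak c_4^\dagger\mathfrak c_k\nabla_k\psi\tag{2.2}$$

in every orthonormal frame. The same holds for $\nabla^\perp\psi$, because the projection commutes with $\mathbb H$. Thus, the derivatives in three independent directions control the fourth. In particular, $|\nabla_4\psi|^2\le\frac34|\nabla\psi|^2$, which gives the refined Kato inequality $|d|\psi||^2\le\frac34|\nabla\psi|^2$.

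Since $\nabla_l\mu_{jk}=\langle i\psi,\mathfrak c_j^\dagger\mathfrak c_k\nabla_l\psi\rangle$ for $j\ne k$, unit elements $q,q'\in\mathbb H$ obey

$$|\langle iq\psi,q'\psi\rangle|\le c_0|\mu|,\qquad|\langle iq\psi,\nabla\psi\rangle|\le c_0(|J|+|\nabla\mu|).\tag{2.3}$$

### b) Second order equations

The Weitzenböck formula reads $\nabla^\dagger\nabla\psi-i\sum_{j<k}\mu_{jk}\mathfrak c_j^\dagger\mathfrak c_k\psi=O(|\psi|)$. With $e=|\nabla\psi|^2+2|\mu|^2$, it gives

$$\tfrac12\Delta|\psi|^2=e+O(|\psi|^2),\qquad\Delta|\psi|\ge\frac e{4|\psi|}-c_0|\psi|.\tag{2.4}$$

For the inequality, compute $\Delta(|\psi|^2+t^2)^{1/2}$, use the refined Kato inequality, and let $t\to0$. The quotient is read as zero where $\psi=0$.

Summing the formula for $\nabla_k\mu_{jk}$ over $k$, and differentiating $J$, gives

$$d^\dagger\mu=-J,\qquad dJ=|\psi|^2F+2Q+\langle i\psi,\mathcal R\psi\rangle.\tag{2.5}$$

As $dF=0$, one has $d^\dagger F=2d^\dagger F^+=-2J+2d^\dagger\varpi$. Therefore

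$$(dd^\dagger+d^\dagger d)F+2|\psi|^2F=-4Q-2\langle i\psi,\mathcal R\psi\rangle+2dd^\dagger\varpi.\tag{2.6}$$

The operator on the left commutes with the Hodge star. By Kato's inequality, both $G=F$ and $G=F^+$ obey

$$2|\psi|^2|G|\le\Delta|G|+c_0|\nabla\psi|^2+c_0(|G|+|\psi|^2+1).\tag{2.7}$$

### c) The stress tensor

As in Section 6b of [T1], introduce

$$T_{jk}=\langle\nabla_j\psi,\nabla_k\psi\rangle+\tfrac12F_{jl}F_{kl}-\tfrac12\delta_{jk}\big(|\nabla\psi|^2+|\mu|^2+\tfrac12|F|^2\big).$$

The terms with $\nabla\psi$ have divergence $\frac12\nabla_k|\mu|^2+J_jF_{jk}+O(|\psi||\nabla\psi|)$. The terms with $F$ have divergence $-\frac12(d^\dagger F)_lF_{kl}=J_lF_{kl}+O(|F|)$. Hence

$$\mathrm{tr}\,T=-e,\qquad|\mathrm{div}\,T|\le c_0(|\psi||\nabla\psi|+|F|).\tag{2.8}$$

Also, $|F|^2=2|F^+|^2-*(F\wedge F)$, so

$$|\nabla\psi|^2+|\mu|^2+\tfrac12|F|^2=e-\tfrac12*(F\wedge F)+O(1+|F|).\tag{2.9}$$

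### d) Global bounds

**Lemma 2.1**: *If $R\ge1$, then $|\psi|\le c_0R$, $\int_Xe\le c_0R^2$ and $\|F\|_{L^{5/3}}\le c_0R^{4/5}$.*

***Proof of Lemma 2.1***: The first two bounds follow from (2.4), by the mean value inequality and by integration. Integrating the inequality in (2.4) gives $\int|\mu|^2/|\psi|\le c_0R$. Integrating (2.7) with $G=F^+$ gives $\int|\psi|^2|\mu|\le c_0R^2$. Hölder's inequality says that

$$\int|\mu|^{5/3}\le\Big(\int|\mu|^2/|\psi|\Big)^{2/3}\Big(\int|\psi|^2|\mu|\Big)^{1/3},\tag{2.10}$$

so $\|F^+\|_{L^{5/3}}\le c_0R^{4/5}$. The cohomology class of $F$ is fixed, so $L^p$ Hodge theory bounds $\|F\|_{L^{5/3}}$ by $c_0(1+\|F^+\|_{L^{5/3}})$. ∎

If $R$ is below any fixed threshold, then $a$ and $F^+$ are bounded. Elliptic estimates then bound $F$ and $\nabla a$ in every $L^p$ with $p<\infty$, which implies the first two bullets of Theorem 1.1. So $R$ is assumed from now on to be as large as needed.

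## 3. A monotone frequency function

### a) The functions $H$ and $N$

Fix a small $r_0<1$. For $x\in X$ and $r\le r_0$, let $\mathrm d=\mathrm{dist}(x,\cdot)$, $\xi=\frac12\nabla \mathrm d^2$ and $u=(1-\mathrm d^2/r^2)_+$. (Weights of this kind appear in [K].) Define functions of $(x,r)$ by

$$H=\frac1{r^4}\int u^2|\psi|^2,\qquad\mathcal D=\frac1{6r^2}\int u^3e,\qquad N=\frac{\mathcal D}H,$$

$$\lambda=r\sqrt H,\qquad m=r^2+r^{-2/5}\|F\|_{L^{5/3}(B(x,r))}.$$

To *rescale at $(x,r)$* is to multiply the metric by $r^{-2}$ and replace $\psi$ by $r\psi=\lambda\phi$, where $\phi=\psi/\sqrt H$. This preserves (2.1). Afterwards $\varpi$, $\mathcal R$ and the Riemann tensor are $O(r^2)$ in every $C^k$. The error terms in (2.4) and the last term in (2.7) therefore gain a factor $r^2$. The rescaled ball of radius $t$ is written $B_t$.

**Lemma 3.1**: *There is a constant $c_*$ such that, wherever $H>0$,*

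$$|r\partial_r\ln H-2N|\le c_*r^2,\qquad\Big|N-\frac{\int u^2|\psi|\,\partial_\xi|\psi|}{\int u^2|\psi|^2}\Big|\le c_*r^2,\tag{3.1}$$

$$r\partial_rN\ge\frac2{r^4H}\int u^2|\nabla_\xi\psi-N\psi|^2-c_*r^2(1+N)-c_*\frac{m^2}{\lambda^2}.\tag{3.2}$$

***Proof of Lemma 3.1***: There are three steps.

<u>Step 1</u>: On the ball, $\nabla u=-2r^{-2}\xi$, and $\nabla\xi$ is the identity up to $O(r^2)$. Let $I=r^{-4}\int u^2\langle\psi,\nabla_\xi\psi\rangle$. Integrating the divergence of $u^2|\psi|^2\xi$ gives $r\partial_rH=2I+O(r^2)H$. Since $u^2\xi=-\frac16r^2\nabla u^3$, (2.4) gives $I=\mathcal D+O(r^2)H$. This proves (3.1).

<u>Step 2</u>: If $\chi$ is $u^3$ or $u^2\mathrm d^2/r^2$, then

$$\Big|\int\chi\,F\wedge F\Big|+\int_{B(x,r)}(1+|F|)\le c_0m^2.\tag{3.3}$$

Indeed, the second integral is at most $c_0r^2m$. For the first, rescale and write $F=d\mathfrak b$ on $B_1$ with $\|\mathfrak b\|_{L^{5/3}_1}\le c_0m$. The integral equals $-\int d\chi\wedge\mathfrak b\wedge F$, and $L^{5/3}_1$ embeds in $L^{5/2}$, the dual of $L^{5/3}$.

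<u>Step 3</u>: Let $\mathfrak e=r^2(\mathcal D+H)+r^{-2}m^2$. Integrate the divergence of $T(u^3\xi,\cdot)$. By (2.8), (2.9) and (3.3),

$$\Big|\mathcal D+r^{-4}\int u^2T(\xi,\xi)\Big|\le c_0\int u^3\big(|T|+r^{-1}|\mathrm{div}\,T|\big)\le c_0\mathfrak e .$$

Discard the term $\frac12|F(\xi,\cdot)|^2\ge0$ from $T(\xi,\xi)$, and use (2.9) and (3.3) again. The result is

$$r\partial_r\mathcal D=-2\mathcal D+r^{-4}\int u^2\mathrm d^2e\ \ge\ 2r^{-4}\int u^2|\nabla_\xi\psi|^2-c_0\mathfrak e .$$

By Step 1, $r^{-4}\int u^2|\nabla_\xi\psi-N\psi|^2=r^{-4}\int u^2|\nabla_\xi\psi|^2-NI+O(r^2)\mathcal D$. The quotient rule now gives (3.2). ∎

Take $r_0$ so small that $c_*r_0^2\le\frac12$, and so that Gaussian coordinates of radius $r_0$ distort distances by less than one percent. Then

$$\tfrac12\le r\partial_r\ln\lambda\le N+2.\tag{3.4}$$

### b) Balls of fixed radius

**Lemma 3.2**: *For each $r\in(0,r_0]$ there is $c_r$ such that $H(x,r)\ge c_r^{-1}R^2$ for all $x$ when $R\ge c_r$.*

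***Proof of Lemma 3.2***: Suppose not. By Lemma 2.1, there are solutions with $R_n\to\infty$ such that $|a_n|$ converges in $L^2$ to a function of norm 1 that vanishes on a ball. Let $U$ be the largest open set on which it vanishes almost everywhere. As $X$ is connected, some $x\in U$ has distance $s_1\in(0,r_0)$ from $X-U$.

The function $h(s)=\lim R_n^{-2}H_n(x,s)$ is continuous, zero at $s_1$, and positive on $(s_1,r_0]$. For $s>s_1$, Lemma 2.1 shows that $m_n/\lambda_n\to0$ uniformly on $[s,r_0]$, and that $N_n(x,r_0)$ is bounded. Then (3.2) bounds $N_n$ on $[s,r_0]$, for large $n$, by a number independent of $s$. By (3.1), $h(s)$ stays away from zero as $s$ decreases to $s_1$. This is a contradiction. ∎

Lemmas 2.1 and 3.2 give a constant $\Lambda_0$ with $N(x,r_0)\le\Lambda_0$ for all $x$. Set $\Lambda=3\Lambda_0+2$.

### c) The curvature on successive scales

**Lemma 3.3**: *Given $\theta>0$, there is $c_\theta$ with the following property. If $8r\le r_0$, $\lambda(x,r)\ge c_\theta$, and $N(x,\cdot)\le\Lambda$ on $[r,8r]$, then*

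$$m(r)\le\theta\,m(8r)+c_\theta\,\lambda(r)^{4/5}\big(N(8r)+r^2\big)^{1/2}.$$

***Proof of Lemma 3.3***: Rescale at $(x,r)$. Put $\mathcal E=N(8r)+r^2$ and $\hat e=\lambda^{-2}e=|\nabla\phi|^2+2\lambda^{-2}|\mu|^2$. By (3.1), $H(8r)\le c_0H(r)$. Hence $|\phi|\le c_0$ on $B_4$ and $\int_{B_4}\hat e\le c_0\mathcal E$. Since $\int_{B_1}|\phi|^2\ge1$, one has $|\phi|\ge c_0^{-1}$ on a set $U\subset B_1$ of measure at least $c_0^{-1}$.

<u>Step 1</u>: Let $k\in[c_0^{-1},c_0]$ be the average of $|\phi|$ on $B_4$. By (2.4),

$$-\tfrac12\Delta(|\phi|-k)^2\ge\frac{k\hat e}{4|\phi|}-\hat e-c_0r^2 .$$

Integrate against a cut-off function and use the Poincaré inequality. This gives $\int_{B_3}|\mu|^2/|\phi|\le c_0\lambda^2\mathcal E$. Integrating (2.7) against a cut-off function gives

$$\int_{B_3}|\phi|^2|G|\le c_0\Big(\mathcal E+\lambda^{-2}\int_{B_4}|G|\Big).\tag{3.5}$$

As $\int_{B_4}|F^+|\le c_0\lambda\mathcal E^{1/2}$, it follows that $\int_{B_3}|\phi|^2|\mu|\le c_0\mathcal E^{1/2}$. Now (2.10), with $\phi$ in place of $\psi$, yields

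$$\|F^+\|_{L^{5/3}(B_3)}\le c_0\lambda^{4/5}\mathcal E^{1/2}.\tag{3.6}$$

<u>Step 2</u>: For each $\theta'>0$, every closed 2-form on $B_3$ obeys

$$\|F\|_{L^{5/3}(B_1)}\le\theta'\|F\|_{L^{5/3}(B_3)}+c_{\theta'}\Big(\|F^+\|_{L^{5/3}(B_3)}+\int_U|F|\Big).\tag{3.7}$$

If not, there are rescaled metrics, sets $U_n$ of measure at least $c_0^{-1}$, and closed forms $F_n$ bounded in $L^{5/3}(B_3)$, for which the left side is 1 and the bracket tends to zero. The metrics may be assumed to converge smoothly.

Write $F_n=d\mathfrak b_n$ with $\mathfrak b_n$ coclosed and bounded in $L^{5/3}_1$. By Rellich's theorem and the interior estimate for $d^++d^\dagger$, a subsequence of $F_n$ converges in $L^{5/3}(B_2)$. The limit is closed, anti-self-dual and not zero. The integral of its norm over $U_n$ tends to zero, so it vanishes on a set of positive measure. It then vanishes to infinite order at a density point of that set, contrary to unique continuation [Ar].

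<u>Step 3</u>: Insert (3.6), and (3.5) with $G=F$, in (3.7). This gives

$$m(r)\le(c_0\theta'+c_{\theta'}\lambda^{-2})\,m(8r)+c_{\theta'}\lambda^{4/5}\mathcal E^{1/2}.$$

Take $\theta'$ small and then $\lambda$ large. ∎

### d) Monotonicity

Define $\bar N(x,r)=r+\sup_{t\in[r,r_0]}\frac rtN(x,t)$.

**Proposition 3.4**: *There are constants $\lambda_0,\kappa>1$ with the following property. Let $\ell(x)$ be the radius where $\lambda(x,\cdot)=\lambda_0$, and let $r\in[\ell(x),r_0]$. Then:*

- *$N(x,r)\le\Lambda$ and $m\le\kappa\lambda^{4/5}$.*
- *$N(x,s)\le\kappa\bar N(x,r)$ for all $s\in[\ell(x),r]$.*
- *The bounded function $\Theta=N+\kappa(r^2-\lambda^{-2/5})$ obeys*
$$r\partial_r\Theta\ge\frac2{r^4H}\int u^2|\nabla_\xi\psi-N\psi|^2+r^2+\lambda^{-2/5}.\tag{3.8}$$

***Proof of Proposition 3.4***: For large $R$, the radius $\ell(x)$ exists by (3.4) and Lemma 3.2. Let $s_1$ be the least number in $[\ell(x),r_0]$ such that $N\le\Lambda$ on $[s_1,r_0]$.

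<u>Step 1</u>: Put $\zeta=m\lambda^{-4/5}\bar N^{-1/2}$. Lemmas 2.1 and 3.2 bound $\zeta$ on $[r_0/8,r_0]$. For $r\in[s_1,r_0/8]$, one has $\lambda(8r)\le8^{\Lambda+2}\lambda(r)$, while $\bar N(8r)$ and $N(8r)+r^2$ are at most $8\bar N(r)$. Apply Lemma 3.3 with $\theta=\frac12 8^{-\Lambda-3}$, taking $\lambda_0\ge c_\theta$. It gives $\zeta(r)\le\frac12\zeta(8r)+3c_\theta$. So $\zeta$ is bounded on $[s_1,r_0]$ independently of $\lambda_0$. The last term in (3.2) is thus at most $c_1\lambda^{-2/5}\bar N$ in size, with $c_1$ independent of $\lambda_0$.

<u>Step 2</u>: By (3.4), $\int_{s_1}^{r_0}\lambda^{-2/5}\,dt/t\le5\lambda_0^{-2/5}$. Choose $\lambda_0$ with $5c_1\lambda_0^{-2/5}\le\frac14$. Given $r\ge s_1$, let $M$ be the maximum of $N$ on $[s_1,r]$. Then $\bar N\le\bar N(r)+M$ on that interval, and integrating (3.2) gives

$$M\le N(r)+\tfrac12c_*r^2(1+M)+\tfrac14(\bar N(r)+M).$$

Hence $M\le2N(r)+c_*r^2+\frac12\bar N(r)$. For $r=r_0$ this is less than $\Lambda$, which forces $s_1=\ell(x)$. The first two bullets follow. The third follows from (3.2), because $r\partial_r(-\lambda^{-2/5})\ge\frac15\lambda^{-2/5}$. ∎

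The first bullet and (3.1) give a comparison that is used often. Suppose that $r\ge\ell(x)$ and $r'\ge\ell(x')$, and that $t=2(r+r'+\mathrm{dist}(x,x'))$ is at most $\min(r_0,Lr,Lr')$. Then

$$H(x,r)\le c_LH(x',t)\le c_LH(x',r').\tag{3.9}$$

Likewise, after rescaling at $(x,r)$, both $\sup|\phi|$ and $\int|\nabla\phi|^2$ over $B_L$ are at most $c_L$, provided that $2Lr\le r_0$.

## 4. Implications of small frequency

Say that a rescaled solution has *smooth bounds* on a set if $F$, $\phi$ and all their covariant derivatives are bounded there independently of the solution.

**Proposition 4.1**: *There is $\varepsilon>0$ with the following property. If $r\le\varepsilon$, $\lambda(x,r)\ge1/\varepsilon$ and $N(x,r)\le\varepsilon$, then the rescaling at $(x,r)$ has smooth bounds and $|\phi|\ge c_0^{-1}$ on $B_{1/8}$.*

The proof is in Section 4b. It relies on the next lemma.

### a) Higher derivatives

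**Lemma 4.2**: *Let $\ell(x)\le r\le r_0/8$. Suppose that either (i) $\lambda(x,r)\le L$, or (ii) $\psi\neq0$ and $r|\nabla\psi|\le L|\psi|$ on $B(x,r)$. Then the rescaling at $(x,r)$ has smooth bounds, depending on $L$, on $B_{1/2}$. In case (ii), also $|\phi|\ge c_L^{-1}$.*

***Proof of Lemma 4.2***: Each estimate below is on a slightly smaller ball than the one before, and $A$ is put in Coulomb gauge.

In case (i), $F$ is bounded in $L^{5/3}$, while $\phi$ and $F^+$ are bounded pointwise. So $A$ is bounded in every $L^p_1$ with $p<\infty$, and the usual bootstrap applies to (2.1).

In case (ii), the normalization of $\phi$ gives $c_L^{-1}\le|\phi|\le c_L$ and $|\nabla\phi|\le c_L$. By case (i), $\lambda$ may be assumed large. Since $m\le\kappa\lambda^{4/5}$, integrating (2.7) against a cut-off function bounds $F$ in $L^1$. The same inequality shows that $(|F|-c_L)_+$ is subharmonic for suitable $c_L$. Hence $F$ and $A$ are bounded pointwise. Equation (2.6) has the form

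$$\nabla^\dagger\nabla F+2\lambda^2|\phi|^2F=\lambda^2h+\mathrm{Riem}*F,\tag{4.1}$$

where $h$ is a quadratic polynomial in $(\phi,\nabla\phi)$ with uniformly smooth coefficients. It suffices to prove for each $k$ that

$$\|F\|_{L^2_k}+\lambda^{-1}\|F\|_{L^2_{k+1}}\le c_{L,k}.\tag{4.2}$$

For $k=0$, pair (4.1) with $\chi^2F$, where $\chi$ is a cut-off function.

Assume (4.2) for $k$. By the Gagliardo-Nirenberg inequalities, $\|\nabla^pf\,\nabla^qg\|_{L^2}$ is bounded when $f$ and $g$ are bounded in $L^2_{p+q}\cap L^\infty$. As $A$ is bounded in $L^2_{k+1}\cap L^\infty$, the Dirac equation bounds $\phi$ in $L^2_{k+2}$. So $h$ is bounded in $L^2_{k+1}$, and $d|\phi|^2$ and $F$ are bounded in $L^2_k\cap L^\infty$. Differentiating (4.1) then shows that $G=\nabla^{k+1}F$ obeys $\nabla^\dagger\nabla G+2\lambda^2|\phi|^2G=\lambda^2h'$, with $h'$ bounded in $L^2$. Pairing with $\chi^2G$ gives

$$\int\chi^2\big(|\nabla G|^2+\lambda^2|G|^2\big)\le c_{L,k}\Big(\lambda^2+\int|d\chi|^2|G|^2\Big)\le c_{L,k}\lambda^2 .$$

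This is (4.2) for $k+1$. ∎

### b) Proof of Proposition 4.1

For small $\varepsilon$, (3.4) gives $r/4\ge\ell(x)$. By Lemma 4.2, it is enough to find $\varepsilon$ for which the hypotheses imply that $\psi\ne0$ and $r|\nabla\psi|\le\varepsilon^{-1}|\psi|$ on $B(x,r/4)$. Suppose that there are counterexamples with $\varepsilon=1/n$, and rescale them. Radii below are in rescaled units.

<u>Step 1</u>: As $N\to0$, the integral of $\lambda^{-2}e$ over each compact subset of $B_1$ tends to zero. So $|\phi|$ converges in $L^2(B_1)$ to a positive constant. Fix $t\in(0,\frac14)$. Then $\lambda(y,s)\to\infty$ and $N(y,s)\to0$ uniformly for $y\in\bar B_{1/2}$ and $s\in[t,\frac14]$. Thus $\limsup_n\sup_y\bar N(y,t)\le4\Lambda t$. Since $t$ is arbitrary, the second bullet of Proposition 3.4 gives

$$\sup\{N(y,s):y\in\bar B_{1/2},\ \ell(y)\le s\le\tfrac14\}\to0 .$$

<u>Step 2</u>: Let $(y_n,s_n)$ be pairs in this range to which Lemma 4.2 applies with a fixed $L$. Rescale at these pairs. As before, $|\phi|$ tends to a positive constant and $\nabla\phi$ tends to zero, and the smooth bounds make this convergence uniform near the center. So $\psi(y_n)\ne0$ for large $n$, and $\mathfrak g=|\nabla\psi|/|\psi|$ obeys

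$$s_n\,\mathfrak g(y_n)\to0.\tag{4.3}$$

<u>Step 3</u>: Case (i) of Lemma 4.2 applies to $s_n=\ell(y_n)$ for any $y_n$. Hence, for large $n$, $\psi$ has no zeros on $\bar B_{1/2}$ and $\mathfrak g\le1/\ell$ there. Let $y_n$ maximize $\mathfrak g\cdot\mathrm{dist}(\cdot,\partial B_{1/2})$ on this ball. The maximum tends to infinity by assumption. Put $s_n=1/\mathfrak g(y_n)\ge\ell(y_n)$. Then $\mathfrak g\le2/s_n$ on $B(y_n,s_n)$, so case (ii) applies with $L=2$. But $s_n\mathfrak g(y_n)=1$, contrary to (4.3). ∎

### c) The regularity scale

Fix $\varepsilon$ as in Proposition 4.1, with $\varepsilon\le\min(r_0/8,1/\lambda_0)$. Take $R$ so large that $\lambda(\cdot,\varepsilon)\ge1/\varepsilon$ everywhere. Define $\rho(x)$ to be the largest $r\le\varepsilon$ such that

$$\lambda(x,r)\le1/\varepsilon\quad\text{or}\quad N(x,r)\le\varepsilon .$$

Then $\rho(x)\ge\ell(x)$, and $N(x,\cdot)>\varepsilon$ on $(\rho(x),\varepsilon]$. By (3.1), $H(x,\rho(x))\le c_0R^2\rho(x)^{2\varepsilon}$. Either Lemma 4.2(i) or Proposition 4.1 applies at $(x,\rho(x))$, so the rescaling there has smooth bounds on $B_{1/8}$. In particular, with $\rho=\rho(x)$,

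$$|F|\le c_0\rho^{-2},\qquad|a|\le c_0\rho^\varepsilon,\qquad|\nabla a|\le c_0\rho^{\varepsilon-1}\qquad\text{on }B(x,\rho/8).\tag{4.4}$$

## 5. Points where the frequency is nearly constant

Fix $p\in X$ and Gaussian coordinates centered at $p$. *From now on, balls, distances, lines and planes are Euclidean in these coordinates.* The functions $H$, $N$ and $\Theta$ keep their definitions. Let $s_0=10^{-3}\varepsilon$. For $r\le s_0$, set

$$S_r=\{x\in B(p,s_0):\rho(x)\le r\},\qquad W(x,r)=\Theta(x,40r)-\Theta(x,20r).$$

Let $x\in S_r$. By (3.8),

$$r^2+\lambda(x,r)^{-2/5}\le c_0W(x,r).\tag{5.1}$$

Choose $t\in[20r,40r]$ where $t\partial_t\Theta\le W/\ln2$, and put $N_x=N(x,t)\in[\varepsilon,\Lambda]$. Then $|N_x-\Theta(x,20r)|\le c_0W(x,r)$.

Now rescale at $(z,r)$, where $z\in S_r$ and $|x-z|\le4r$, and move $z$ to the origin. Define $P_x(y)=\nabla_{y-x}\phi-N_x\phi$. Before rescaling, the vector field $\xi$ for $x$ is $(y-x)+O(|y-x|^2)$. So (3.8), (3.9) and (5.1) give

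$$\int_{B_{10}}|P_x|^2\le c_0W(x,r).\tag{5.2}$$

The compactness arguments below involve only the function $f=|\phi|$. It is bounded in $L^\infty\cap L^2_1(B_{10})$, and its $L^2$ norm is bounded below. It obeys $|\partial_vf-kf|\le|\nabla_v\phi-k\phi|$ for every vector $v$ and real $k$. The following fact will be applied to its limits:

$$\text{If }f\ne0,\ (y-x)\cdot\nabla f=k'f\text{ and }\partial_vf=kf\text{ on }B_{10},\text{ with }v,k,k'\text{ constant, then }k=0.\tag{5.3}$$

Indeed, both operators act on $f$ as scalars, so their commutator annihilates $f$. That commutator is $\partial_v$.

### a) Approximating planes

**Lemma 5.1**: *For each $z\in S_r$ there is an affine 2-plane $\Pi$ such that $\mathrm{dist}(x,\Pi)^2\le c_0r^2W(x,r)$ for all $x\in S_r\cap B(z,r)$.*

***Proof of Lemma 5.1***: Choose $x_0$ in this set with $W(x_0,r)$ at most twice the infimum. It may be assumed that $W(x_0,r)$ is small, since otherwise any plane through $z$ will do. Rescale at $(z,r)$, and consider the quadratic form $\mathfrak q(v)=\min_{k\in\mathbb R}\int_{B_{10}}|\nabla_v\phi-k\phi|^2$ on $\mathbb R^4$.

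Its third smallest eigenvalue is at least $c_0^{-1}$. If not, there is a sequence with $W(x_0,r)\to0$, orthonormal $v_1,v_2,v_3$, and bounded $k_j$, such that $\nabla_{v_j}\phi-k_j\phi\to0$ in $L^2$. By (5.2), a weak limit of $f$ satisfies the hypotheses of (5.3). So $k_j\to0$, and then $\nabla\phi\to0$ in $L^2$ by (2.2). Also $r\to0$, by (5.1). Now (3.1) gives $N(z,r)\to0$, whereas $N(z,r)\ge\varepsilon$.

Let $\Pi$ pass through $x_0$, parallel to the two lowest eigenvectors. Then

$$\mathrm{dist}(x,\Pi)^2\le c_0\,\mathfrak q(x-x_0)\le c_0\int_{B_{10}}|P_{x_0}-P_x|^2\le c_0W(x,r).\qquad∎$$

### b) Triangles

A *$b$-triangle at scale $r$* is a triple $x_0,x_1,x_2\in S_r$ with $|x_j-x_0|\le4r$, such that $|x_1-x_0|\ge br$ and $x_2$ is at distance at least $br$ from the line through $x_0$ and $x_1$. Its *defect* is $\mathfrak w=\sum_jW(x_j,r)$. A subset of $S_r$ of diameter at most $4r$ either contains a $b$-triangle or lies within $br$ of a line.

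Rescale at $(x_0,r)$. If $y\in B_{10}$ is at distance at least $t$ from the plane of the triangle, then the vectors $y-x_j$ are uniformly independent. So (2.2) gives, at $y$,

$$|\nabla\phi|\le c_{b,t}\Big(|\phi|+\sum_j|P_{x_j}|\Big),\qquad|\nabla^\perp\phi|\le c_{b,t}\sum_j|P_{x_j}|.\tag{5.4}$$

**Lemma 5.2**: *Fix $b$. Take a sequence of solutions, charts, scales $r$ and $b$-triangles with $\mathfrak w\to0$, rescaled at $(x_0,r)$. Along a subsequence, the planes of the triangles converge to a plane $\Pi$, $\Theta(x_0,20r)$ converges to some $N_\infty\ge\varepsilon$, and $f$ converges in $L^2(B_{10})$ to a function that is homogeneous of degree $N_\infty$ about each point of $\Pi$. Moreover, suppose that $z_n\to z\in B_5$ in the rescaled coordinates.*

- *If $z\in\Pi$, then $\Theta(z_n,tr)\to N_\infty$ for each fixed $t\in(0,1]$.*
- *If $z\notin\Pi$, then there is $t>0$ such that Proposition 4.1 applies at $(z_n,tr)$ for large $n$. In particular, $\rho(z_n)\ge tr$.*

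***Proof of Lemma 5.2***: Arrange that the vertices and the numbers $N_{x_j}$ converge, that the rescaled metrics converge to a constant metric, and that $f$ converges weakly in $L^2_1$ to $f_\infty$. By (5.2), the limits obey $(y-x_j)\cdot\nabla f_\infty=N_{x_j}f_\infty$. Subtracting these equations and using (5.3) shows that the three degrees agree. Affine combinations of the equations give the homogeneity.

Next, $H(z_n,10r)\ge c_0^{-1}H(x_0,r)$ by inclusion of balls, and $\lambda(x_0,r)\to\infty$ by (5.1). As $N\le\Lambda$ above the scale $\ell$, it follows for each fixed $t$ that $\lambda(z_n,tr)\to\infty$ and $H(z_n,tr)\ge c_t^{-1}H(x_0,r)$. By (3.1), both $N(z_n,tr)$ and $\Theta(z_n,tr)$ converge to

$$\int u^2f_\infty\,(y-z)\cdot\nabla f_\infty\Big/\int u^2f_\infty^2,$$

where $u$ is the limiting weight with center $z$ and radius $t$. This equals $N_\infty$ if $z\in\Pi$. If $z\notin\Pi$, then (5.4) gives $|\nabla f_\infty|\le c_{b,z}f_\infty$ near $z$. The quotient is then at most $c_{b,z}t$, which is less than $\varepsilon$ for small $t$. ∎

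### c) The curvature near a triangle

**Proposition 5.3**: *Let $x_0,x_1,x_2$ be a $b$-triangle at scale $r$ with defect $\mathfrak w$. If $|x-x_0|\le4r$ and $\theta r\le\rho(x)\le r$, then*

$$\int_{B(x,\rho(x)/20)}|F|\le c_{b,\theta}\,r^2\,\mathfrak w .$$

***Proof of Proposition 5.3***: Write $\rho=\rho(x)$ and $c=c_{b,\theta}$. By (4.4), $\mathfrak w$ may be assumed small. Then (3.9) and (5.1) give $\lambda(x,\rho)>1/\varepsilon$, so Proposition 4.1 applies at $(x,\rho)$. Rescale at $(x_0,r)$. By (3.9), there are smooth bounds and $|\phi|\ge c^{-1}$ on the image of $B(x,\rho/9)$.

For small $\mathfrak w$, the plane of the triangle misses $B(x,\rho/10)$. Otherwise, Lemma 5.2 would produce a function that is homogeneous of positive degree about a point and yet bounded below near it. So (5.4) holds on $B(x,\rho/20)$.

Now form $\mu$, $J$ and $Q$ from $\phi$. One has $\mu(\phi)=\lambda^{-2}(F^+-\varpi)$ and $J(\phi)=-d^\dagger\mu(\phi)$. The smooth bounds therefore give

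$$|\mu(\phi)|+|\nabla\mu(\phi)|+|J(\phi)|+|dJ(\phi)|\le c\lambda^{-2}.$$

Write $\nabla_j^\perp\phi=\nabla_j\phi-q_j\phi$, with $q_j\in\mathbb H$ bounded. Expanding and using (2.3) shows that $\langle i\nabla_j^\perp\phi,\nabla_k^\perp\phi\rangle$ differs from $Q_{jk}(\phi)$ by at most $c\lambda^{-2}$. The second identity in (2.5), together with (5.4), now gives

$$|F|\le c\Big(\sum_j|P_{x_j}|^2+\lambda^{-2}+r^2\Big).$$

Integrate, use (5.1) and (5.2), and undo the rescaling. ∎

## 6. Summing over locations and scales

For a measure $\sigma$ on $\mathbb R^4$, let $\beta_\sigma(y,s)^2=s^{-4}\inf_\Pi\int_{B(y,s)}\mathrm{dist}(\cdot,\Pi)^2d\sigma$, where the infimum is over affine 2-planes. The following is the discrete Reifenberg theorem of [NV1, Theorem 3.4].

*There are universal constants $\delta_*>0$ and $C_*\geq1$ with the following property. Let $B(x_j,t_j)$ be finitely many disjoint balls, with $t_j\le t$ and with centers in a ball of radius $t$. Let $\sigma=\sum t_j^2\delta_{x_j}$. Suppose that*

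$$\int_{B(x,r)}\int_0^r\beta_\sigma(y,s)^2\,\frac{ds}s\,d\sigma(y)\le\delta_*r^2\quad\text{for all }x\text{ and all }r\le2t.\tag{6.1}$$

*Then $\sum t_j^2\le C_*t^2$.*

### a) Balls with a small drop in frequency

**Lemma 6.1**: *There is $\eta>0$ with the following property. Take finitely many disjoint balls $B(x_j,t_j)$, with $t_j\le t\le s_0/2$ and with centers in a ball of radius $t$. If $x_j\in S_{t_j}$ and $\Theta(x_j,80t)-\Theta(x_j,t_j)\le\eta$ for all $j$, then $\sum t_j^2\le C_*t^2$.*

***Proof of Lemma 6.1***: Use induction on the number of balls, for all $t$ at once. Let $\sigma_s$ be the part of $\sigma$ that comes from balls with $t_j\le s$. For $s\le t$, those of these balls that are centered in $B(x,s)$ satisfy the hypotheses with $s$ in place of $t$. Removing one of them and using induction gives

$$\sigma_s(B(x,s))\le(C_*+1)s^2.\tag{6.2}$$

For $s>t$, the same bound follows by applying this argument to the whole family.

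Let $y$ be a center with $\beta_\sigma(y,s)\ne0$. Then $B(y,s)$ contains another center. By disjointness, every center in $B(y,s)$, including $y$, has $t_j\le s$. So Lemma 5.1 gives $\beta_\sigma(y,s)^2\le c_0s^{-2}\int_{B(y,s)}W(\cdot,s)\,d\sigma_s$. By Fubini's theorem and (6.2), the left side of (6.1) is at most

$$c_0\sum_{x_j\in B(x,2r),\ t_j\le r}t_j^2\int_{t_j}^rW(x_j,s)\frac{ds}s\ \le\ c_0\eta r^2 .$$

For small $\eta$, the Reifenberg theorem completes the induction. ∎

### b) A tree of balls

Let $c_\diamond$ be a universal constant such that, for $b\le1$, a $b$-separated subset of a ball of radius 2 has at most $c_\diamond b^{-4}$ points, with at most $c_\diamond b^{-1}$ of them within $3b$ of any given line. Fix $\gamma\le\frac1{10}$ with $144C_*c_\diamond\gamma\le\frac12$.

Next fix $\delta\in(0,\min(\gamma/6,\eta/2)]$ with the following property. If a $\gamma$-triangle at scale $r$ has defect at most $3\delta$, then

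$$\Theta(y,\gamma r/6)\ge\Theta(x_0,20r)-\eta/2\quad\text{for all }y\in S_{\delta r}\text{ with }|y-x_0|\le4r.\tag{6.3}$$

Such a $\delta$ exists by Lemma 5.2. Given counterexamples with $\delta\to0$, its second bullet puts the limit of the points $y$ on $\Pi$, and its first bullet then gives a contradiction.

Fix $s\le s_0/4$ and let $r_k=\gamma^ks$. For each $k\ge0$, choose a maximal $r_k$-separated subset of $S_{\delta r_k}\cap B(p,s)$. Its elements are the *nodes* of level $k$. A node $v$ has a position $x_v$ and a radius $r_v=r_k$. If $k\ge1$, its *parent* is a nearest node of level $k-1$, which is at distance less than $r_{k-1}$. There are finitely many nodes, since $\rho\ge\ell\ge(c_0R)^{-1}$. At most $c_\diamond$ have level 0.

Write $w\preceq v$ if $w$ is $v$ or a descendant of $v$. In that case $|x_w-x_v|\le\frac{10}9r_v$. An *antichain* is a set of pairwise incomparable nodes.

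The balls $B(x_v,r_v/6)$ of an antichain are disjoint. This is clear for nodes of equal level. If $r_w<r_v$, let $w'\succeq w$ be the node one level below $v$. Its parent is not $v$, so $|x_{w'}-x_v|\ge r_v/2$. Hence $|x_w-x_v|\ge(\frac12-\frac19)r_v>r_v/3$.

Let $\mathcal C(v)$ be the maximum of $\sum r_w^2$ over antichains of nodes $w\preceq v$.

**Proposition 6.2**: *There is a constant $K$, depending only on the fixed data, such that $r_v^2\le\mathcal C(v)\le Kr_v^2$ for every node.*

***Proof of Proposition 6.2***: The lower bound is trivial. Put $\tau(v)=\max_{w\preceq v}\Theta(x_w,200r_v)$. This does not increase from parent to child. Let $\mathcal P(\tau)$ be the maximum of $\mathcal C(v)/r_v^2$ over nodes with $\tau(v)\le\tau$, or zero if there are none. Fix such a node $v_0$, and an antichain $\mathcal A$ of nodes $\preceq v_0$.

<u>Step 1</u>: Call $v\preceq v_0$ *good* if the set

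$$Y_v=\{x_w:\ w\preceq v,\ \Theta(x_w,20r_v)>\tau-\delta\}$$

contains a $\gamma$-triangle at scale $r_v$, and *bad* otherwise. Such a triangle has defect at most $3\delta$. By (6.3), each child $w$ of a good node has $\Theta(x_w,r_w/6)\ge\tau-\eta$.

On the path from $v_0$ to each node of $\mathcal A$, take the first node that is bad or lies in $\mathcal A$. These nodes form an antichain $\mathcal B$. Either $\mathcal B=\{v_0\}$, or each of its nodes has a good parent. In the latter case Lemma 6.1 applies to the balls $B(x_v,r_v/6)$ with $t=2r_{v_0}$. In both cases,

$$\textstyle\sum_{v\in\mathcal B}r_v^2\le144C_*r_{v_0}^2 .$$

<u>Step 2</u>: If $v$ is bad, then $Y_v$ lies within $\gamma r_v$ of a line. Let $w$ be a child with $\tau(w)>\tau-\delta$. As $200\gamma\le20$, some $w'\preceq w$ has $x_{w'}\in Y_v$. So $x_w$ is within $3\gamma r_v$ of the line. There are at most $c_\diamond\gamma^{-1}$ such children, and at most $c_\diamond\gamma^{-4}$ children in all. Sum over $\mathcal A$, grouping its nodes by the node of $\mathcal B$ above them. This gives

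$$\mathcal P(\tau)\le144C_*\big(1+c_\diamond\gamma\,\mathcal P(\tau)+c_\diamond\gamma^{-2}\,\mathcal P(\tau-\delta)\big).$$

By the choice of $\gamma$, it follows that $\mathcal P(\tau)\le c_0(1+\mathcal P(\tau-\delta))$. Since $|\Theta|\le c_0$, a bounded number of iterations bounds $\mathcal P$. ∎

Each level is an antichain, so level $k$ has at most $c_0(s/r_k)^2$ nodes. Consequently, for $t\le s$,

$$S_t\cap B(p,s)\text{ is covered by }c_0(s/t)^2\text{ balls of radius }t.\tag{6.4}$$

### c) Proof of the first bullet of Theorem 1.1

It is enough to show that $\int_{B(p,s)}|F|\le c_0s^2$ for $s\le s_0/4$. There are three steps.

<u>Step 1</u>: By (4.4), the part of $B(p,s)$ where $\rho>\delta s$ contributes at most $c_0s^2$. The rest is covered by the sets

$$U_v=\{x\in B(p,s)\cap B(x_v,r_v):\ \gamma\delta r_v<\rho(x)\le\delta r_v\}.$$

Each $U_v$ is covered by $c_0$ balls $B(x,\rho(x)/20)$ with $x\in U_v$. So (4.4) and Proposition 5.3 give

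$$\int_{U_v}|F|\le c_0r_v^2\qquad\text{and}\qquad\int_{U_v}|F|\le c_b\,r_v^2\,\mathfrak w.\tag{6.5}$$

Here $\mathfrak w$ is the defect of any $b$-triangle at scale $r_v$ in $\{x_w:w\preceq v\}$.

<u>Step 2</u>: Give each node the weight

$$\mathfrak m_v=\mathcal C(v)-\sum_{w\text{ a child of }v}\mathcal C(w)\ \ge0 .$$

The sum telescopes, so $\sum_{w\preceq v}\mathfrak m_w=\mathcal C(v)\in[r_v^2,Kr_v^2]$. The total weight is at most $c_0s^2$.

Fix $j\geq1$ such that $b=\gamma^j$ obeys $c_\diamond Kb\le\frac14$. For $w\preceq v$, put $V(w,v)=1$ if $w$ is fewer than $j$ levels below $v$, and $V(w,v)=W(x_w,r_v)$ otherwise. Let $\Omega_v=\sum_{w\preceq v}\mathfrak m_wV(w,v)$.

For fixed $w$, the intervals $[20r_v,40r_v]$ with $v\succeq w$ are disjoint. As $\Theta$ is monotone and bounded, $\sum_{v\succeq w}V(w,v)\le j+c_0$. Therefore

$$\textstyle\sum_v\Omega_v\le c_0s^2.\tag{6.6}$$

<u>Step 3</u>: It remains to prove that $\int_{U_v}|F|\le c_0\Omega_v$. If $\Omega_v\ge\frac14r_v^2$, use the first bound in (6.5).

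Otherwise, consider the nodes $w\preceq v$ with $V(w,v)\le2\Omega_v/r_v^2$. They have total weight at least $\frac12r_v^2$, by Chebyshev's inequality. They are all at least $j$ levels below $v$, because $2\Omega_v/r_v^2<1$.

Suppose that their positions lay within $br_v$ of a line. The nodes above them that are exactly $j$ levels below $v$ would then lie within $3br_v$ of it. There are at most $c_\diamond/b$ of those, so the total weight would be at most $(c_\diamond/b)Kb^2r_v^2\le\frac14r_v^2$. This is a contradiction.

Hence their positions contain a $b$-triangle at scale $r_v$, and its defect is at most $6\Omega_v/r_v^2$. The second bound in (6.5) gives the claim, and (6.6) finishes the proof. ∎

### d) Proof of the second bullet of Theorem 1.1

Take $\alpha=\varepsilon$. By (4.4), $|a|^{1/\varepsilon-1}|\nabla a|\le c_0$. So $|a|^{1/\varepsilon}$ is uniformly Lipschitz, which gives the Hölder bound. By (6.4), the set $\{\rho\le t\}\subset X$ has volume at most $c_0t^2$. Since $(1-\varepsilon)(2+\varepsilon)<2$, (4.4) bounds $\int_X|\nabla a|^{2+\varepsilon}$. ∎

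## 7. The limit

This section proves the remaining bullets of Theorem 1.1. Fix a sequence with $R_n\to\infty$ and its limit data.

### a) Smooth convergence

Over $X-Z$, replace $(A_n,a_n)$ by $g_n(A_n,a_n)$. Let $Y\subset X-Z$ be a compact domain with smooth boundary. By (4.4), $\rho_n$ has a positive lower bound near $Y$. So all covariant derivatives of $F_n$ and $a_n$ are bounded there. The gauge invariant section $a_n\otimes a_n^\dagger$ of $\mathrm{End}(\mathbb S^+)$ is thus bounded in every $C^k$, and it converges smoothly to $\nu\otimes\nu^\dagger$.

For large $n$, define $h_n=a_n^\dagger\nu/|a_n^\dagger\nu|:Y\to S^1$. Then

$$h_na_n=\frac{(a_n\otimes a_n^\dagger)\nu}{\langle\nu,(a_n\otimes a_n^\dagger)\nu\rangle^{1/2}}\ \to\ \nu\quad\text{smoothly.}$$

Write $h_n(A_n)=\hat A+i\mathfrak b_n$. By (2.5),

$$|a_n|^2\mathfrak b_n=-\langle ih_na_n,\nabla_{\hat A}(h_na_n)\rangle-R_n^{-2}d^\dagger(F_n^+-\varpi).$$

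The right side tends smoothly to $-\langle i\nu,\nabla_{\hat A}\nu\rangle=0$. So the connections converge smoothly too.

Finally, $h_n\to1$ in $L^2_1(Y)$, so the integral cohomology class of $h_n$ vanishes for large $n$. Thus $h_n$ has a logarithm, and it extends to $X-Z$. Exhausting $X-Z$ by such domains and taking a diagonal sequence proves the third bullet.

### b) The structure of $Z$

First, $\sup_Z\rho_n\to0$. Indeed, suppose that $x_n\in Z$ and $\rho_n(x_n)\ge t>0$ along a subsequence. Lemma 3.2 gives $\lambda(x_n,\rho_n(x_n))\ge c_t^{-1}R_n$. So Proposition 4.1 applies at this scale, and it gives $|a_n|(x_n)\ge c_t^{-1}$. This contradicts the uniform convergence of $|a_n|$ to $|\nu|$.

It follows that (6.4) holds with $Z$ in place of $S_t$. This gives the Hausdorff measure and volume bounds in the fourth bullet.

Pass to a subsequence along which the measures $R_n^{-2}e_n\,d\mathrm{vol}$ converge. By Lemma 3.2, $\Theta_n(x,r)$ then converges for every $x$ and $r$. The limit $\Theta_\infty$ is bounded, and non-decreasing in $r$. Define $W_\infty$ from it. Lemma 5.1 passes to the limit, with $Z\cap B(p,s_0)$ in place of $S_r$. So $\sigma=\mathcal H^2\llcorner(Z\cap B(p,s_0))$ obeys

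$$\beta_\sigma(z,r)^2\le c_0r^{-2}\int_{B(z,r)}W_\infty(\cdot,r)\,d\sigma$$

for $z\in Z\cap B(p,s_0)$. As $\sigma(B(x,r))\le c_0r^2$, Fubini's theorem gives

$$\int\!\!\int_0^{s_0}\beta_\sigma(z,r)^2\frac{dr}r\,d\sigma(z)\le c_0\int\!\!\int_0^{s_0}W_\infty(x,r)\frac{dr}r\,d\sigma(x)<\infty .$$

Azzam and Tolsa [AT] proved that a Borel set of finite $\mathcal H^2$ measure is countably 2-rectifiable if the restriction $\sigma$ of $\mathcal H^2$ to it has $\int_0^1\beta_\sigma(z,r)^2dr/r<\infty$ for $\sigma$-almost every $z$. This completes the proof of the fourth bullet.

### c) The limit of the curvature

The proof of the last bullet has three parts.

*Part 1*: By the first bullet, a subsequence of $F_n$ converges weakly to a closed, measure valued 2-form $\mathcal F$ with $|\mathcal F|(B(x,r))\le c_0r^2$. Off $Z$ it equals $\hat F=-iF_{\hat A}$, which is therefore integrable. The density bound implies that the remainder is $\zeta\,\mathcal H^2\llcorner Z$ for a bounded Borel 2-form $\zeta$.

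At $\mathcal H^2$-almost every $z\in Z$ in a given chart, the following hold (see [S] for the density theorems):

- $Z$ has an approximate tangent plane $\Pi$, and $z$ is a Lebesgue point of $\zeta$.
- $r^{-2}\int_{B(z,r)}|\hat F|\to0$ as $r\to0$.
- $z$ belongs to a subset $Z'\subset Z$ that has the same approximate tangent plane at $z$, and on which $W_\infty(\cdot,r)\to0$ uniformly as $r\to0$.

The last item uses Egorov's theorem for the monotone family $\Theta_\infty(\cdot,r)$.

Fix such a $z$, and rotate and translate the coordinates so that $z=0$ and $\Pi=\{y^1=y^2=0\}$. The rescalings of $\mathcal F$ converge to $\zeta(z)\,\mathcal H^2\llcorner\Pi$. This limit is closed, so $dy^1\wedge\zeta(z)=dy^2\wedge\zeta(z)=0$. Thus $\zeta(z)=\vartheta\,dy^1\wedge dy^2$ with $|\vartheta|\le c_0$. Since $\frac i{2\pi}F_A=-\frac1{2\pi}F$, it remains to show that $\vartheta\in\pi\mathbb Z$.

*Part 2*: Choose scales $t_k\to0$ and triples in $Z'$ with $x_0=z$ whose rescalings converge to $0$ and two orthonormal vectors of $\Pi$. Then choose indices $n_k$ so large that two things hold:

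- The triples are $\frac12$-triangles at scale $t_k$ for the $n_k$-th solution, with defects tending to zero.
- The curvatures, rescaled at $(z,t_k)$, converge weakly to $\vartheta\,dy^1\wedge dy^2\,\mathcal H^2\llcorner\Pi$.

By Lemma 5.2, on compact subsets of $B_5-\Pi$ there are smooth bounds, and $|\phi|$ is bounded below. On these sets $F\to0$ uniformly, because it does so weakly. Also $\mu(\phi)=O(\lambda^{-2})\to0$, and $\nabla^\perp\phi\to0$ uniformly by (5.2) and (5.4).

Let $\Phi_k$ be the integral of $F$ over the unit disk in the $(y^1,y^2)$ plane. By Stokes' theorem, the integral over any translate of this disk by a vector of $\Pi\cap B_1$ is $\Phi_k+o(1)$. Test $F$ against $\chi_1(y^1,y^2)\chi_2(y^3,y^4)\,dy^3\wedge dy^4$. Here $\chi_1$ is supported in the disk of radius 2 and equals 1 on the unit disk, while $\chi_2$ is supported in the unit disk and has integral 1. The result is that $\Phi_k\to\vartheta$.

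*Part 3*: Consider the real subbundle $\mathbb H\phi$ along the boundary circle of the disk. As $\mathbb H$ is parallel, its second fundamental form is $O(|\nabla^\perp\phi|/|\phi|)$, which tends to zero. So parallel transport around the circle carries $\phi$ to within $o(1)$ of $\mathbb H\phi$.

This parallel transport is $e^{-i\Phi_k}+o(1)$, since the rescaled curvature of $\mathbb S^+$ tends to zero. By (2.3), $i\phi$ is asymptotically orthogonal to $\mathbb H\phi$. Taking the inner product with $i\phi$ gives $\sin\Phi_k\to0$. Hence $\vartheta\in\pi\mathbb Z$, and Theorem 1.1 is proved. ∎

## 8. Proof of Proposition 1.2

The forms $\mu(\nu)$ and $J(\nu)$ vanish on $X-Z$. By (2.3), both $\mathbb H\nu$ and $\nabla_{\hat A}\nu$ are orthogonal to $i\mathbb H\nu$. In complex rank 4, counting dimensions gives $\mathbb S^+\otimes E=\mathbb H\nu\oplus i\mathbb H\nu$. So $\nabla_{\hat A}\nu$ takes values in $\mathbb H\nu$, which is therefore a parallel real form of $\mathbb S^+\otimes E$.

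The curvature of $\mathbb S^+\otimes E$ is then real and skew-symmetric, hence traceless. This says that $4F_{\hat A}+\mathrm{tr}\,\mathcal R=0$. It follows that $\mathcal Z$ is the limit of the closed forms $\frac i{2\pi}(2F_{A_n}+\frac12\mathrm{tr}\,\mathcal R)$, each of which represents $2c_1(E)+\frac12c_1(\mathbb S^+)$.

If this class is not zero, then $\mathcal Z\ne0$, and so $\mathcal H^2(Z)>0$. The limit of the curvatures then has a singular part, which excludes a bound in $L^p$ for any $p>1$. ∎
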